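\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{acor}[athm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\fS}{\mathfrak{S}}
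\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfX}{\mathbf{X}}
\newcommand{\Hrel}{H^{\mathrm{rel}}}
\newcommand{\Hur}{\mathrm{Hur}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\sgn}{\mathrm{sgn}}

\title[The secondary term for branched covers]{The secondary term in the count of branched covers of the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hurwitz stack, secondary term, unstable cohomology, nodal covers, arc complex}
\subjclass[2020]{11R45, 11R58, 14H10, 14H30, 55R80}

\begin{document}
\begin{abstract}
We count degree $d$ covers of the projective line over $\mathbb{F}_q$ with Galois group $\mathfrak{S}_d$, for every $d\ge5$ and every sufficiently large $q$ prime to $d!$. The number of covers of discriminant $X$ is $c_1X+c_2X^{5/6}+O(X^{5/6-\delta})$, where $c_2$ is negative, depends on the genus only modulo $3$, and is given by explicit Euler products. This extends to all these degrees, over $\mathbb{F}_q(t)$, the secondary term that Roberts conjectured for cubic fields. The proof rests on a vanishing theorem of slope $1/2$ for the homology of a Hurwitz space of nodal covers relative to its nodal locus.
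\end{abstract}
\maketitle

\section{Introduction}
Let $\cH_{g,d}$ be the moduli stack of degree $d$ maps from a smooth curve of genus $g$ to a curve of genus $0$. Its rational cohomology stabilises as $g$ grows. Bianchi \cite{Bianchi} describes the stable value, building on the theorems of Landesman--Levy \cite{LL1,LL2}. Over a finite field, stable cohomology accounts for the leading term in the number of covers, and in this way \cite{LL2} proves a function field version of Bhargava's conjecture \cite{Bhargava}.

We are concerned with the next term, which stable cohomology does not see. Such a term is known for cubic and for quartic fields. For $d\ge5$ none was known over any global field; see \cite[\S1]{Ma} for a recent account. Our main result determines it over $\bF_q(t)$ in every degree $d\ge5$.

\begin{nota}\label{nota:local}
For a place $P$ of $\bF_q(t)$ we put $|P|=q^{\deg P}$. If $A$ is an \'etale algebra of degree $d$ over the completion at $P$, we write $N(A)$ for its discriminant exponent. For a prime $\fp$ of $A$ we write $\deg\fp$ for the degree of its residue field over $\bF_q$.

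A \emph{local condition} $\Omega$ assigns to each $P$ a set $\Omega_P$ of isomorphism classes of such algebras, containing all classes for almost all $P$. We let $\cF_\Omega(g)$ be the set of isomorphism classes of degree $d$ extensions $K/\bF_q(t)$ of genus $g$ whose Galois closure has group $\fS_d$ and whose completions $K_P$ lie in $\Omega_P$. These fields have discriminant $X=q^{2g+2d-2}$. For $v=0$ and for $v^3=1/q$ we put
\begin{gather*}
E_\Omega(v)=\frac{1}{(1-v^2)(1-qv^2)}\prod_PE_P(v),\\
E_P(v)=(1-|P|^{-1})(1-v^{\deg P})\sum_{A\in\Omega_P}\frac{|P|^{-N(A)}}{\#\Aut(A)}\prod_{\fp}(1+v^{\deg\fp}).
\end{gather*}
The product converges absolutely, as $E_P(v)=1+O(|P|^{-4/3})$ for almost all $P$.
\end{nota}

\begin{athm}\label{thm:A}
Let $d\ge5$. There exist $\delta>0$ and $q_0$, depending only on $d$, such that for every prime power $q\ge q_0$ prime to $d!$ and every local condition $\Omega$ we have, as $g\to\infty$,
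\[
\#\cF_\Omega(g)=\frac{q}{q-1}\Big(E_\Omega(0)+\frac13\sum_{v^3=1/q}E_\Omega(v)\,v^g\Big)X+O(X^{5/6-\delta}).
\]
\end{athm}
Here $E_\Omega(0)$ is Bhargava's product of local masses, and $|v|^gX=q^{(d-1)/3}X^{5/6}$. Without local conditions, the secondary term is non-zero in every genus.

\begin{acor}\label{cor:B}
Suppose that every $\Omega_P$ contains all algebras, and let $b_g=4,2,1$ for $g\equiv0,1,2\pmod3$ respectively. Then, uniformly in $g$,
\[
\frac13\sum_{v^3=1/q}E_\Omega(v)\,v^g=-b_g\,q^{-\lfloor g/3\rfloor-1}\big(1+O(q^{-1/3})\big).
\]
In particular, for large $q$, the count falls short of its leading term by an amount of exact order $X^{5/6}$.
\end{acor}

\begin{rem}
The secondary term for cubic number fields was conjectured by Roberts \cite{Roberts} and proved in \cite{BST,TT}; for function fields see \cite{Zhao,Kural,Ahlquist}. Shankar--Tsimerman \cite{ST} treat smoothed counts of quartic number fields, and Chang \cite{Chang} treats quartic algebras over $\bF_q[t]$. These works use parametrisations of rings of small rank. For larger $d$ and squarefree discriminant, Ma \cite{Ma} bounds the exponent of the remainder from above, for instance by $0.886$, $0.917$ and $0.947$ for $d=5,6,7$. Numerical data over $\bQ$ are in \cite{Malle}.
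\end{rem}

\begin{rem}\label{rem:lowdegree}
For $v=q^{-1/3}$, the product over $\fp$ in $E_P(v)$ is $\zeta_A(1/3)/\zeta_A(2/3)$. If we put $d=3$ in Notation \ref{nota:local} and impose no condition, $E_\Omega(v)$ becomes $\zeta(2/3)/\zeta(2)\zeta(5/3)$, which is the quotient appearing in the cubic secondary term of \cite{BST}. Our proof does not cover $d=4$: Lemma \ref{lem:H0} fails there, because of the cubic resolvent.
\end{rem}

\begin{rem}
The exponent $\lfloor g/3\rfloor+1$ in Corollary \ref{cor:B} is the first degree beyond the stable range for polynomials in the $\kappa$ classes on the moduli space of curves. It would be interesting to derive the secondary term from tautological relations. We do not construct a periodicity isomorphism on the cohomology of $\cH_{g,d}$, and we make no attempt to optimise $\delta$ or $q_0$.
\end{rem}

To prove Theorem \ref{thm:A} we allow the covers to acquire nodes. Fix a non-empty finite set $S\subset\bP^1$ and the behaviour of the covers near $S$. Let $\Hur_n^+$ be the space of covers with monodromy $\fS_d$ whose discriminant outside $S$ has degree $n$, and which have at worst one simple ramification point or one node in each fibre outside $S$. Let $\jmath$ be the inclusion of the locus of smooth covers.

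Let $W$ and $W'$ be the irreducible representations of $\fS_d$ with partitions $(d-1,1)$ and $(d-2,2)$. Each cover makes them into sheaves on $\bP^1$. Removing $S$ and the images of the nodes and taking $H^1_c$, we obtain sheaves $H(W)$ and $H(W')$ on $\Hur_n^+$. We put
\[
\cK(n,j,j')=R\Gamma_c\big(\Hur_n^+;\,R\jmath_*\bQ_\ell\otimes\Lambda^jH(W)\otimes\Lambda^{j'}H(W')\big);
\]
see Subsection \ref{subsec:nodal} for details. The constants in the next two statements depend only on $d\ge5$.

\begin{athm}\label{thm:C}
There is a constant $C$ such that $H^{2n-i}(\cK(n,j,j'))=0$ whenever $2i<n-j-j'-C$.
\end{athm}

\begin{athm}\label{thm:D}
There are constants $s>1/3$, $0<\theta<1$ and $C$ such that, over any finite field of characteristic greater than $d$, all Frobenius weights on the cohomology of $\cK(n,j,j')$ are at most
\[
2n+j+j'-s(n-j-\theta j')+C.
\]
\end{athm}

Theorem \ref{thm:D} is not a formal consequence of Theorem \ref{thm:C}, since $R^k\jmath_*\bQ_\ell$ has weight $2k$. We deduce Theorem \ref{thm:A} from it as follows. Let $L_K$ and $L'_K$ be the Artin $L$-functions of $W$ and $W'$. Up to factors that are easily controlled, the Frobenius traces on the complexes $\cK(n,j,j')$ have generating series
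\[
\sum_KT^{n(K)}\frac{L_K(w)\,L'_K(w')}{L_K(qT^2)\,L'_K(qT^2)},
\]
where $n(K)$ is the degree of the discriminant. Setting $w=w'=qT^2$ recovers the count of fields. The functional equation of $L_K$ carries the pole responsible for the leading term to the divisor $q^3T^2w^2=1$, and this divisor meets the curve $w=qT^2$ at $T^6=q^{-5}$. We compute the residue along the divisor where $w$ is large, and Theorem \ref{thm:D} allows us to transport it to the points of intersection.

Several ingredients have precedents. The use of the Koszul algebra $\mathrm{grad}\,\bQ[\fS_d]$ of \cite{BianchiPMQ} in Subsection \ref{subsec:hard} follows Wen \cite[\S3]{Wen}, who applies it to ordinary Hurwitz spaces; that method builds on \cite{EVW,RW,BM}. Our complex of necks is a geometric form of the $E_2$-cell attachments of Galatius--Kupers--Randal-Williams \cite{GKRW}. Combining a functional equation with convexity is the standard technique for multiple Dirichlet series \cite{DGH}.

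\subsection*{Conventions}
We fix $d\ge5$, put $G=\fS_d$, and let $c\subset G$ be the set of transpositions. Thus $\bQ[c]=\bQ\oplus W\oplus W'$. Homology has rational coefficients, and $\widetilde C_*$ denotes augmented simplicial chains. The letter $C$ stands for constants depending only on $d$, and $C_N$ for constants depending only on $d$ and $N$; they may change from line to line.

We use the following form of the Clebsch--Hurwitz theorem \cite{Kluitmann,BianchiPMQ}. Two tuples in $c^n$ that generate $G$ and have the same product lie in one braid orbit. For $n\ge2d-2$, every permutation of the same parity as $n$ is the product of such a tuple.

\section{Arcs and half-discs in branched covers}
\label{sec:arcs}
In this section $\Sigma$ is a compact connected oriented surface with a chosen interval $I\subset\partial\Sigma$. No constant will depend on $\Sigma$.

\subsection{Arcs preserving the monodromy group}
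\begin{defn}
A \emph{marked cover} $x$ of $\Sigma$ consists of finitely many interior marked points and a principal $G$-bundle on their complement, trivialised over $I$. The local monodromy at each marked point must be trivial or a transposition; in the second case we speak of a \emph{branch point}. We call $x$ \emph{full} on a connected subsurface if its monodromy group there is $G$, and simply full if it is full on $\Sigma$.

A \emph{neck} of $x$ is an isotopy class of closed discs in the interior of $\Sigma$ that contain exactly two marked points, both branch points, and have trivial boundary monodromy.
\end{defn}

\begin{defn}
Fix a non-empty finite set $O\subset\partial\Sigma$ and a set of $m$ marked points of $x$. An \emph{arc system} $\alpha$ is an isotopy class of families of arcs from $O$ to distinct points of this set. The arcs must be disjoint away from $O$, and their interiors must avoid all marked points. We write $x_\alpha$ for the marked cover obtained by cutting along $\alpha$. We let $\bfX(x)$ be the simplicial complex of those $\alpha$ for which $x_\alpha$ has the same monodromy group as $x$.
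\end{defn}

For simple covers of a disc, a sharp form of the next lemma is in \cite[\S3.1]{Wen}.

\begin{lem}\label{lem:X}
Let $h$ be the maximal length of a chain of subgroups of the monodromy group of $x$. Then $\widetilde H_i(\bfX(x))=0$ for $i\le m-h-2$.
\end{lem}
\begin{proof}
The complex $\mathbf A$ of all arc systems is $(m-2)$-connected \cite[Proposition 7.2]{HW}. Let $G_\alpha$ be the monodromy group of $x_\alpha$ at a fixed boundary point outside $O$. Regluing one arc of $\alpha$ adds a free generator to the fundamental group. Call the arc \emph{essential} if the monodromy of that generator is not in $G_\alpha$. A face of $\alpha$ has the same group as $\alpha$ exactly when it contains all essential arcs.

Filter $\widetilde C_*(\mathbf A)$ by the index of $G_\alpha$. The first step is $\widetilde C_*(\bfX(x))$. The other quotients are sums of complexes $\widetilde C_*(\bfX(x_\beta))[\#\beta]$, where $\beta$ is a non-empty system all of whose arcs are essential, and $O$ is replaced by its preimage. Each such $G_\beta$ is a proper subgroup, so by induction on $h$ these quotients are acyclic in degrees $\le m-h-1$. The long exact sequence gives the claim.
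\end{proof}

From now on $h$ denotes the maximal length of a chain of subgroups of $G$.

\subsection{Decompositions into full pieces}
\begin{defn}
A \emph{half-disc} of $x$ is an isotopy class of discs $\Delta\subset\Sigma$ that are cut off by a properly embedded arc avoiding the marked points, and satisfy $\Delta\cap\partial\Sigma\subset I$. For $x$ full, the $p$-simplices of the complex $\bfQ(x)$ are the flags $\Delta_0\subset\dots\subset\Delta_p$ that cut $\Sigma$ into $p+2$ pieces on each of which $x$ is full.
\end{defn}

\begin{prop}\label{prop:Q}
Put $b=2d-2$, $r=b\cdot\#c$, $a=r+h+b$ and $f(i)=a(i+2)-b$. If $x$ is full and has more than $f(i)$ branch points, then $\widetilde H_i(\bfQ(x))=0$.
\end{prop}
\begin{proof}
We argue by induction on $i\ge-1$, for all surfaces at once. We move a cycle away from several necks, and then use these necks to build a cone point.

\emph{Step 1.} Let $y$ be full with $n>f(i)-r$ branch points. Define $\bfX(y)$ using arcs from one point of $\partial\Sigma\setminus I$ to the branch points. We claim that $\widetilde H_i(\bfQ(y))$ is spanned by the images of the groups $\widetilde H_i(\bfQ(y_\alpha))$, for $\alpha$ a vertex of $\bfX(y)$.

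Consider the augmented double complex spanned by pairs of a $p$-simplex of $\bfQ(y)$ and a $p'$-simplex in the complex $\bfX$ of its outermost piece, with $p,p'\ge-1$. Filter it by the number of branch points in the largest half-disc $\Delta$. The first step is $\widetilde C_*(\bfX(y))[-1]$. It has no homology in degree $i-1$, because $n\ge i+h+2$. The other quotients are sums of complexes
\[
\widetilde C_{*-1}(\bfQ(y|_\Delta))\otimes\widetilde C_*(\bfX(y|_{\Sigma\setminus\Delta})).
\]
Suppose that one of them has homology in bidegree $(p,p')$ with $p+p'=i-1$. Then $p\le i$, and the induction hypothesis and Lemma \ref{lem:X} give
\[
n\le f(p-1)+p'+h+1\le f(i-1)+h,
\]
which is false. So the total complex has no homology in degree $i-1$.

Now filter by $p'$ instead. The first page consists of the groups $\widetilde H_p(\bfQ(y_\alpha))$ for $p'$-simplices $\alpha$. Those with $p'\ge1$ and $p=i-p'$ vanish by induction, as $n-p'-1>f(i-p')$. Hence the first differential surjects onto $\widetilde H_i(\bfQ(y))$, as claimed.

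\emph{Step 2.} Let $y$ be full with more than $f(i)-b$ branch points, and obtain $y'$ by marking one more unbranched point $z$. We claim that the forgetful map $\bfQ(y')\to\bfQ(y)$ is injective on $\widetilde H_i$.

Let $\widetilde\Sigma$ be the universal cover, based at $z$, of the complement of the marked points of $y$. Lift to $\widetilde\Sigma$ the arcs bounding a flag of $\bfQ(y)$. By the Birman exact sequence, the flags of $\bfQ(y')$ above the given one correspond to the regions into which these lifts cut $\widetilde\Sigma$. The regions are the vertices of a tree whose edges are the lifts, and passing to a face collapses edges; compare \cite{KLS}. The augmented chain complex of a tree is exact. Therefore the kernel of $\widetilde C_*(\bfQ(y'))\twoheadrightarrow\widetilde C_*(\bfQ(y))$ is a sum of complexes $\widetilde C_{*-1}(\mathrm{Lk}\,\Delta)$, one for each vertex $\Delta$ and each lift of its arc.

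The link of $\Delta$ is the join $\bfQ(y|_\Delta)*\bfQ(y|_{\Sigma\setminus\Delta})$. If $i_1+i_2=i-2$ then $f(i_1)+f(i_2)=f(i)-b$. By induction we get $\widetilde H_{i-1}(\mathrm{Lk}\,\Delta)=0$, and the claim follows.

\emph{Step 3.} Applying Step 1 a total of $r$ times, we see that $\widetilde H_i(\bfQ(x))$ is spanned by classes from the complexes $\bfQ(x_\alpha)$, with $\alpha$ a system of $r$ arcs. Some $b$ of these arcs have the same monodromy. Joining them in consecutive pairs gives $d-1$ disjoint necks in a neighbourhood of $\alpha$.

Let $x'$ be obtained by collapsing these necks to unbranched marked points $z_1,\dots,z_{d-1}$, and let $x''$ be obtained by forgetting these points. Both are full. The map $\bfQ(x_\alpha)\to\bfQ(x)$ factors through $\bfQ(x')$. By Step 2, the map $\bfQ(x')\to\bfQ(x'')$ is injective on $\widetilde H_i$.

Choose successively disjoint arcs from $I$ to the points $z_k$. Cutting along such an arc preserves fullness. So, by pushing $z_k$ around a suitable loop, we can arrange that the transposition of the $k$th neck, read along the $k$th arc, is $(k,k+1)$. Let $\Delta$ be a thin half-disc containing these arcs. The flags of $\bfQ(x')$ whose half-discs all contain $\Delta$ form a subcomplex that maps isomorphically onto $\bfQ(x'')$. This subcomplex therefore carries all of $\widetilde H_i(\bfQ(x'))$. Since $x$ is full on $\Delta$, its image in $\bfQ(x)$ lies in the star of the vertex $\Delta$. Hence $\widetilde H_i(\bfQ(x'))\to\widetilde H_i(\bfQ(x))$ is zero.
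\end{proof}

\section{The complex of necks}
\label{sec:necks}

\subsection{Definitions and statement}
Fix a principal $G$-bundle over the boundary components of $\Sigma$ that do not contain $I$. Consider the covers of $\Sigma$ with $n$ branch points in standard position, no other marked points, and an identification with this bundle. Let $\cG_\Sigma$ be the union over $n$ of the action groupoids of the surface braid groups on these covers.

When $\Sigma$ is a rectangle with bottom edge $I$ we write $\cG$. Its objects are the tuples of transpositions. Juxtaposition makes $\cG$ a strict monoidal groupoid. It also makes $\cG_\Sigma$ a left $\cG$-module, if we put the standard branch points in a rectangle attached to $\Sigma$ at one end of $I$.

\begin{nota}
Let $x\in\cG_\Sigma$, and let $\sigma$ be a possibly empty set of disjoint necks. Write $\Sigma_\sigma$ for the complement of their interiors, and $E_\sigma\to\Sigma_\sigma$ for the branched $G$-cover given by $x$. For a representation $V$ of $G$ we put
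\[
H(V)=H_1(E_\sigma)\otimes_GV,\qquad \Hrel(V)=H_1(E_\sigma,E_\sigma|_I)\otimes_GV.
\]
The functor $\Hrel(V)$ sends juxtaposition to direct sum.
\end{nota}

\begin{defn}\label{defn:Phi}
A \emph{block} of degree $e$ is an expression $\Lambda^eH(V)$ or $\Sym^eH(V)$, with $V\in\{W,W',W\oplus W'\}$. A \emph{coefficient system} is an expression
\[
\Phi=\Phi_1\otimes\dots\otimes\Phi_N\otimes\Lambda^{j'}H(W')\otimes\Sym^{j''}H(W\oplus W'),
\]
where the $\Phi_i$ are blocks of total degree $j$. We call these blocks \emph{ordinary}, and the last two \emph{special}. For a constant $\theta$ to be fixed in Theorem \ref{thm:vanishing}, we put
\[
|\Phi|=j+j'+j'',\qquad \|\Phi\|=j+\theta(j'+j'').
\]
We write $\Phi^{\mathrm{rel}}$ for the same expression with $\Hrel$ in place of $H$.
\end{defn}

\begin{defn}
The \emph{complex of necks} of $x$ is
\[
\cN(x;\Phi)=\bigoplus_\sigma\Phi(x,\sigma)\otimes\det(\bQ^\sigma)[\#\sigma].
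\]
Its differential forgets one neck at a time and uses the maps induced by inclusion. We let $\cN^f(x;\Phi)$ be the subcomplex on those $\sigma$ for which $x$ is full on $\Sigma_\sigma$. We write $\cM_\Sigma(n,\Phi)$ for the chains, with coefficients in $\cN^f(-;\Phi)$, on the part of $\cG_\Sigma$ with $n$ branch points.
\end{defn}

The goal of this section is the following result.

\begin{thm}\label{thm:vanishing}
There is $0<\theta<1$, depending only on $d$, such that $H_i(\cM_\Sigma(n,\Phi))\ne0$ implies both
\[
n-|\Phi|\le2i+C_N\qquad\text{and}\qquad n-\|\Phi\|\le\tfrac52i+C_N.
\]
\end{thm}

\subsection{Algebras and bar constructions}
Fix the types of the blocks, and let $\Phi^{\mathrm{rel}}_*$ be the sum of the systems $\Phi^{\mathrm{rel}}$ over all degrees of the blocks. It sends juxtaposition to tensor product. Taking normalised chains, we obtain a differential graded algebra, an ideal and a left module:
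\begin{gather*}
\cE=C_*(\cG;\cN(-;\Phi^{\mathrm{rel}}_*)),\qquad \cE^f=C_*(\cG;\cN^f(-;\Phi^{\mathrm{rel}}_*)),\\
\cM=C_*(\cG_\Sigma;\cN^f(-;\Phi^{\mathrm{rel}}_*)).
\end{gather*}
We also use the subalgebra $\cE'=\bQ\oplus\cE^f$. All these are graded by $n$ and by the degrees of the blocks. For a linear function $\kappa$ of the gradings, we write $\kappa(A)\le e$ if $A$ is concentrated in gradings where $\kappa\le e$.

\begin{lem}\label{lem:Tor}
With $a$ as in Proposition \ref{prop:Q}, we have
\begin{align*}
n(\Tor^{\cE}_p(\bQ,\bQ))&\le p,& n(\Tor^{\cE}_p(\bQ,\cM))&\le p+h,\\
n(\Tor^{\cE'}_p(\bQ,\bQ))&\le ap,& n(\Tor^{\cE'}_p(\bQ,\cM))&\le a(p+1).
\end{align*}
\end{lem}
\begin{proof}
Filter the normalised bar complexes by the number of necks. The associated graded is the bar complex for the groupoids of pairs $(x,\sigma)$. Fix a pair with $k$ necks, and collapse each neck to a marked point. The resulting marked cover $\bar x$ has $n-k$ marked points, of which $n-2k$ are branch points.

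Decompositions of $(x,\sigma)$ into $p+1$ factors correspond to flags of $p$ half-discs of $\bar x$. The stabiliser of a flag is the product of the automorphism groups of the factors. So, in the bar complex of $\cM$, the pair contributes the chains on $\Aut(x,\sigma)$ with coefficients in
\[
\Phi^{\mathrm{rel}}_*(x,\sigma)\otimes\det(\bQ^\sigma)\otimes\widetilde C_*(\mathbf P)[k+1],
\]
where $\mathbf P$ is the complex of admissible flags.

Over $\cE'$ we have $\mathbf P=\bfQ(\bar x)$. Homology in degree $p$ then forces $n-2k\le a(p-k+1)$, which gives the fourth bound. The third follows, since $\Tor_p^{\cE'}(\bQ,\bQ)=\Tor_{p-1}^{\cE'}(\bQ,\cE^f)$ for $p\ge1$.

Over $\cE$, the complex $\mathbf P$ is the nerve of the poset of half-discs that contain a marked point and have full complement. Define $\bfX(\bar x)$ using arcs from one point of $I$ to all marked points. Taking regular neighbourhoods maps its poset of simplices to this poset. The fibres in the sense of Quillen are arc complexes of discs, which are contractible \cite[\S3]{HV}. Thus $\mathbf P\simeq\bfX(\bar x)$. By Lemma \ref{lem:X}, homology in degree $p$ forces $p-k-1\ge n-k-h-1$, which is the second bound.

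For the first bound, $\mathbf P$ is formed by the half-discs containing some but not all marked points of a disc, and the shift is $k+2$. By the same argument $\mathbf P$ is equivalent to the $(n-k-2)$-skeleton of a contractible complex. Hence $p\ge n$.
\end{proof}

\begin{lem}\label{lem:algebra}
Let $\cR$ be $\cE$ or $\cE'$, and let $B\neq0$ be a graded quotient algebra of $H_0(\cR)$. Suppose that for all $p\ge0$
\[
\kappa(B)\le\beta,\qquad\kappa(\Tor^{\cR}_{p+1}(\bQ,B))\le\alpha p,\qquad\kappa(\Tor_p^{\cR}(\bQ,\cM))\le\alpha p+\beta'.
\]
Then $\kappa(H_i(\cM))\le\alpha i+\beta+\beta'$.
\end{lem}
\begin{proof}
Let $M$ be a module graded in $n\ge0$. Filtering $\cR\otimes^{\mathbb L}_{\cR}M$ by the grading $n$ of the left factor shows that $H_i(M)$ is a subquotient of $\bigoplus_pH_{i-p}(\cR)\otimes\Tor_p^{\cR}(\bQ,M)$.

Apply this to the fibre $M$ of $\cR\to B$. Its group $\Tor_p$ is $\Tor_{p+1}^{\cR}(\bQ,B)$, which lives in $n>0$. Induction on $n$ then gives $\kappa(H_i(\cR))\le\alpha i+\beta$. Now apply it to $M=\cM$.
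\end{proof}

\subsection{A vanishing line of slope one half}\label{subsec:hard}
Let $\cE_0$ be the part of $\cE$ with $|\Phi|=0$, and let $B=H_0(\cE_0)$. The algebra $B$ is generated by $c$, subject to $s\cdot t=t\cdot(tst)$ and $t\cdot t=0$.

Order the generators compatibly with the larger letter that they move. The relations rewrite any product of two generators whose larger letters do not increase as zero or as a lexicographically smaller product. There are $d!$ words with increasing larger letters. Moreover $B$ surjects onto the $d!$-dimensional algebra $\mathrm{grad}\,\bQ[G]$ associated with the filtration by word length in $c$. So these words form a Poincar\'e--Birkhoff--Witt basis. We recover the result of \cite{BianchiPMQ} that $B\cong\mathrm{grad}\,\bQ[G]$ is Koszul. In particular $n(B)\le d-1$, and $\Tor_p^B(\bQ,\bQ)$ lives in grading $n=p$.

We abbreviate $T_p=\Tor_p^{\cE}(\bQ,B)$, a right $B$-module.

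\begin{lem}\label{lem:trivialaction}
The elements of $c$ act by zero on $T_p$.
\end{lem}
\begin{proof}
Consider the groupoid of objects of $\cG$ equipped with an arc from the top edge to a branch point. Let $\cE^\bullet$ be its chains, with coefficients in the complex of necks of the cover cut along the arc. This is an $\cE$-bimodule, and forgetting the arc is a bimodule map $\cE^\bullet\to\cE$.

We may straighten the arc so that it ends at the first branch point, or at the last. This gives $\cE^\bullet\simeq\bQ[c]\otimes\cE$ as right modules, and $\cE^\bullet\simeq\cE\otimes\bQ[c]$ as left modules. By the first description $\cE^\bullet\otimes^{\mathbb L}_{\cE}B$ is discrete, and equals the part of $H_0(\cE^\bullet)$ with $|\Phi|=0$. By the second, this left module is $B\otimes\bQ[c]$, and it maps to $B$ by multiplication.

So the action $T_*\otimes\bQ[c]\to T_*$ is obtained by applying $-\otimes^{\mathbb L}_{\cE}B$ to $\bQ\otimes^{\mathbb L}_{\cE}\cE^\bullet\to\bQ$. This is a map between discrete modules in gradings $n=1$ and $n=0$, hence it is null.
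\end{proof}

\begin{lem}\label{lem:three}
The group $T_2$ vanishes in grading $n=3$, $|\Phi|=0$.
\end{lem}
\begin{proof}
For $|\Phi|=0$ we have $T_2=\bQ\otimes_BH_1(\cE_0)$. Let $x$ be a triple of transpositions, with stabiliser $\Gamma$ in the braid group on three strands.

The group $\Gamma$ is transitive on the necks of $x$, if there are any. Indeed, $x$ with a chosen neck is isomorphic to some $(s,s,t)$ with its obvious neck. Here $t$ is the product of $x$ and $\langle s,t\rangle$ is its monodromy group. So $x$ determines $s$ up to conjugation by $t$, and the full twist realises that conjugation. It follows that $H_1(\Gamma)$ surjects onto the summand of $H_1(\cE_0)$ belonging to $x$.

A power of a half twist that lies in $\Gamma$ gives a class in $c\cdot H_1(\cE_0)$. It remains to show that such classes span $H_1(\Gamma)$. Let $\bar\Gamma\subset\mathrm{PSL}_2(\mathbb Z)$ be the image of $\Gamma$. Its index is the size of the braid orbit of $x$ modulo conjugation by the product. According as $x$ generates $\fS_2$, $\fS_2^2$, $\fS_3$, $\fS_3\times\fS_2$ or $\fS_4$, the index is $1$, $3$, $4$, $3$ or $4$. In the remaining case $\fS_2^3$ we have $\bar\Gamma=\Gamma(2)$.

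In every case the modular curve has genus zero. So $H_1(\bar\Gamma)$ is spanned by the loops around the cusps, and their sum is zero. A common positive power of these loops lifts to positive powers of half twists in $\Gamma$. The sum of the lifts is a multiple of the central class, and it is non-zero because its exponent sum is positive. Thus the lifts span $H_1(\Gamma)$.
\end{proof}

\begin{prop}\label{prop:hard}
For $\kappa=n-|\Phi|$ we have $\kappa(H_i(\cM))\le2i+C$.
\end{prop}
\begin{proof}
By Lemmas \ref{lem:Tor} and \ref{lem:algebra} it suffices to prove $\kappa(T_p)\le2p-2$ for $p\ge1$. By Lemma \ref{lem:trivialaction}, the change of rings spectral sequence reads
\[
T_p\otimes\Tor^B_e(\bQ,\bQ)\Longrightarrow\Tor^{\cE}_{p+e}(\bQ,\bQ).
\]
By Lemma \ref{lem:Tor}, the part of $T_p$ with $n>p$ is killed by differentials from the terms $T_{p-e+1}\otimes\Tor_e^B(\bQ,\bQ)$ with $2\le e\le p+1$. Note that $T_0=\bQ$.

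The group $T_1$ vanishes for $|\Phi|=0$, so it receives no differential. Hence it lives in $n=1$ and $|\Phi|\ge1$, as required.

Let $p\ge2$. Gradings with $n\le p$ satisfy the bound. By induction, the terms with $e\le p$ have $\kappa\le2(p-e)+e\le2p-2$. The term with $e=p+1$ lives in $n=p+1$ and $|\Phi|=0$. This satisfies the bound if $p\ge3$, and Lemma \ref{lem:three} excludes it if $p=2$.
\end{proof}

\subsection{The special blocks}
We next prove a vanishing line with a worse slope, in which the special blocks count for less. In this subsection $\kappa=n-j-j'/2$.

\begin{lem}\label{lem:H0}
We have $\kappa(H_0(\cE'))\le2d+4$.
\end{lem}
\begin{proof}
Let $x\in\cG$ be full, and suppose $\kappa>2d+4$. We must show that the coinvariants of $\Aut(x)$ on $\Phi^{\mathrm{rel}}(x,\emptyset)$ are spanned by the image of $\Phi^{\mathrm{rel}}(x,\{\nu\})$, for some neck $\nu$ with full complement.

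Put $t=(1,2)$. By the Clebsch--Hurwitz theorem we may assume that $x$ consists of $2m+1$ copies of $t$ followed by a full tuple $y$, with $2m\ge n-2d$. Let $U\cong\bQ^{2m}$ be the first homology of the double cover of a disc around the first $2m+1$ points. Write $V^-$ for the $(-1)$-eigenspace of $t$ on $V$. Then
\[
\Hrel(V)=(U\otimes V^-)\oplus H^{\mathrm{out}}(V),
\]
where the last summand comes from the complement of the disc. As representations of $\fS_{d-2}$, the space $W^-$ is trivial of dimension $1$, and $W'^-$ is standard of dimension $d-3\ge2$.

Let $\mathbb G$ be the Zariski closure of the image of $\Aut(x)$ acting on $\Hrel(W\oplus W')$. We claim that $\mathbb G$ contains $\Sp(U\otimes W^-)\times\Sp(U\otimes W'^-)$, acting trivially on $H^{\mathrm{out}}$. It contains the diagonal $\Sp(U)$, by \cite{ACampo}.

Given $g\in\fS_{d-2}$, let $\mu$ be the automorphism of $x_0=(t,t,t,y)$ that drags the neck around the first two points along a loop with monodromy $g$. We recover $x$ from $x_0$ by replacing either the third point or the first by a cluster of $2m-1$ points. Each choice gives an orthogonal decomposition $U=U_0\oplus U_1$, with $U_1$ belonging to the cluster, and an isomorphism
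\[
\Hrel(V)(x)\cong\Hrel(V)(x_0)\oplus(U_1\otimes V^-).
\]
The two isomorphisms differ by an element of $\Sp(U)$. Cabling $\mu$ gives two automorphisms of $x$, which act in the respective decompositions by $\mu_*\oplus1$ and $\mu_*\oplus(1\otimes g^{\pm1})$. Hence $\mathbb G$ contains $1\oplus(1\otimes g)$.

Conjugate $\mathrm{Hom}(U_0,U_1)\subset\mathfrak{sp}(U)$ by these elements. Since $\bQ[\fS_{d-2}]$ surjects onto $\mathrm{End}(W^-)\times\mathrm{End}(W'^-)$, the Lie algebra of $\mathbb G$ contains the off-diagonal parts of both $\mathfrak{sp}(U\otimes W^-)$ and $\mathfrak{sp}(U\otimes W'^-)$. These generate the two Lie algebras, which proves the claim.

As a functor of $U\otimes W^-$ and $U\otimes W'^-$, the system $\Phi^{\mathrm{rel}}$ is a sum of products of two Schur functors, with at most $j+1$ and $j+j'+1$ rows respectively. By our assumption on $\kappa$, these numbers are at most $2m-2$ and $(2m-2)(d-3)$.

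Let $V_1\subset V_2$ be symplectic spaces and $S_\lambda$ a Schur functor with $e\le\dim V_1$ rows. Then $S_\lambda V_1$ surjects onto the $\Sp(V_2)$-coinvariants of $S_\lambda V_2$. Indeed, an invariant polynomial in $e$ vectors is a function of their Gram matrix, and every alternating $e\times e$ matrix is the Gram matrix of vectors in $V_1$.

We may therefore replace $U$ by the subspace $U_1$ belonging to the last $2m-1$ copies of $t$. The resulting classes come from the complement of the neck around the first two points.
\end{proof}

\begin{prop}\label{prop:soft}
We have $\kappa(H_i(\cM))\le\alpha i+C$, where $\alpha=2a+2d+4$.
\end{prop}
\begin{proof}
Put $B'=H_0(\cE')$, so that $\Tor_1^{\cE'}(\bQ,B')=0$. Filter $B'$ by $n$. For $p\ge1$, Lemmas \ref{lem:Tor} and \ref{lem:H0} give
\[
\kappa(\Tor_{p+1}^{\cE'}(\bQ,B'))\le a(p+1)+2d+4\le\alpha p.
\]
Now apply Lemma \ref{lem:algebra}.
\end{proof}

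\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
For $\Phi^{\mathrm{rel}}$, the first inequality is Proposition \ref{prop:hard}. Averaging it with Proposition \ref{prop:soft}, with weight $1/(2\alpha)$ on the latter, gives the second inequality for $\theta=1-1/(4\alpha)$.

It remains to replace $\Hrel$ by $H$. When $x$ is full on $\Sigma_\sigma$ there is an exact sequence $0\to H(V)\to\Hrel(V)\to V\to0$ with constant quotient. We remove this quotient one dimension and one block at a time. So let $0\to H_a\to H_b\to\bQ\to0$ be exact, and suppose that the inequalities hold with $H_b$ in a given block. We have exact sequences
\begin{gather*}
0\to\Sym^eH_a\to\Sym^eH_b\to\Sym^{e-1}H_b\to0,\\
0\to\Lambda^{e+1}H_a\to\Lambda^{e+1}H_b\to\Lambda^eH_a\to0.
\end{gather*}
The first gives the inequalities for $\Sym^eH_a$, with the constant increased by at most $5/2$. By the second, homology in degree $i$ for $\Lambda^eH_a$ forces homology in degree $i$ for $\Lambda^{e+1}H_b$ or in degree $i-1$ for $\Lambda^{e+1}H_a$. Induction on $i$ gives the inequalities for $\Lambda^eH_a$, with the constant increased by at most $1$.
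\end{proof}

\section{Nodal covers and weights}
\label{sec:weights}
In this section we work over an arbitrary finite field of characteristic greater than $d$. We prove Theorems \ref{thm:C} and \ref{thm:D}.

\subsection{The space of nodal covers}\label{subsec:nodal}
A \emph{boundary datum} is a non-empty finite set $S$ of closed points of $\bP^1$, together with an \'etale algebra $A_P$ of degree $d$ over the local field at each $P\in S$.

Let $\cB_n$ be the space of effective divisors of degree $n$ on $\bP^1\setminus S$ with multiplicities at most $2$. We write them as $D_1+2D_2$ with $D_1+D_2$ reduced, and we stratify $\cB_n$ by $\deg D_2$. The locus $D_2\ne\emptyset$ is a normal crossings divisor. Let $\cJ$ be the derived direct image of $\bQ_\ell$ from its complement. The $l$th cohomology sheaf of $\cJ$ has stalk $\Lambda^l(\bQ_\ell^{D_2})(-l)$.

\begin{defn}
The space $\Hur_n^+$ parametrises finite flat covers of $\bP^1$ of degree $d$ with geometric monodromy group $G$, equipped with an identification with the ring of integers of $A_P$ over the formal neighbourhood of each $P\in S$. Outside $S$, we require the cover to be \'etale locally the union of $d-2$ sheets and a double cover, and the discriminant to lie in $\cB_n$.
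\end{defn}

To deform a double cover is to deform its discriminant. So $\pi\colon\Hur_n^+\to\cB_n$ is \'etale, and it is finite over each stratum. A point above $D_1+2D_2$ consists of a smooth cover $x$, simply branched along $D_1$, and a pair of sheets above each point of $D_2$.

A representation $V$ as in Definition \ref{defn:Phi} gives a local system outside $S$ and the discriminant. Extend it by direct image across the simple points of the discriminant. Let $H(V)$ be the first direct image with compact supports of this sheaf, along the projection to $\Hur_n^+$. Its stalk is $H^1_c(\bP^1\setminus(S\cup D_2);V)$, which has weights at most $1$. The groups $H^0_c$ and $H^2_c$ vanish, since $V^G=0$. Thus every coefficient system $\Phi$ defines a constructible sheaf on $\Hur_n^+$.

\begin{defn}\label{defn:AY}
For $Y=\bQ[c]$ we put $\cA_Y=\pi_!\Phi$. Its stalk at $D_1+2D_2$ is
\begin{equation}\label{eq:stalk}
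\bigoplus_x\Phi\big(H^1_c(\bP^1\setminus(S\cup D_2);-)\big)\otimes\bigotimes_{z\in D_2}Y_z,
\end{equation}
where $x$ runs over the smooth covers above, and $Y_z$ is the fibre at $z$ of the local system associated with $Y$.

Smoothing one node does not affect the factors $Y_z$ at the others. So for the invariant line $Y=\bQ\subset\bQ[c]$, formula \eqref{eq:stalk} defines a subsheaf $\cA_\bQ\subset\cA_{\bQ[c]}$. In both cases we put
\[
\cK_Y(S,n,\Phi)=R\Gamma_c(\cB_n;\cJ\otimes\cA_Y).
\]
\end{defn}
The complex $\cK(n,j,j')$ from the introduction is the case $Y=\bQ[c]$ and $\Phi=\Lambda^jH(W)\otimes\Lambda^{j'}H(W')$.

\begin{prop}\label{prop:comparison}
Let $\Sigma$ be a sphere with $\deg S$ holes. Then $H^{2n-i}(\cK_{\bQ[c]}(S,n,\Phi))$ is isomorphic to a direct summand of $H_i(\cM_\Sigma(n,\Phi))\otimes\bQ_\ell$. Moreover $\bigoplus_{j,j'}H^*(\cK(n,j,j'))$ has dimension at most $C^{n+\deg S}$.
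\end{prop}
\begin{proof}
Pass to the algebraic closure, and lift $S$ and the tame algebras $A_P$ to the Witt vectors. All our sheaves are defined over this base, commute with base change, and are lisse on the strata. After ordering the points, each stratum has a relative normal crossings compactification, along which the sheaves are tame by Abhyankar's lemma. So we may compute over $\mathbb C$, as in \cite[\S7]{EVW}.

Let $\widetilde\cB_n\to\cB_n$ be the real oriented blow-up along the locus $D_2\neq\emptyset$. The direct image of the constant sheaf is $\cJ$. Hence our complex is $R\Gamma_c(\widetilde\cB_n;\cA_{\bQ[c]})$.

The space $\widetilde\cB_n$ is a manifold with corners whose interior is $\Conf_n(\Sigma)$. Its open face of codimension $k$ is aspherical, and its fundamental group is the stabiliser in the braid group of $k$ disjoint discs containing two points each. The open faces of the universal cover are therefore contractible manifolds of dimension $2n-\#\sigma$, indexed by the systems $\sigma$ of such discs.

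By \eqref{eq:stalk} and Poincar\'e duality on $E_\sigma$, the stalk along the face $\sigma$ is $\bigoplus_x\Phi(x,\sigma)$. Here $x$ runs over the covers with the prescribed boundary for which $\sigma$ consists of necks and which are full on $\Sigma_\sigma$. The maps between stalks are induced by inclusion. So the compactly supported cochains of the universal cover are $\bigoplus_x\cN^f(x;\Phi)[-2n]$. Taking homotopy orbits of the braid group, we obtain the summand of $\cM_\Sigma(n,\Phi)[-2n]$ with the prescribed monodromy around the boundary component containing $I$.

For the last statement, each stratum has a Fox--Neuwirth decomposition into at most $C^{n+\deg S}$ cells. The total rank of the sheaves satisfies a bound of the same form.
\end{proof}

Theorem \ref{thm:C} follows from Proposition \ref{prop:comparison} and Theorem \ref{thm:vanishing}.

\subsection{Neutral and charged nodes}
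We say that a complex \emph{has weights $\le w$} if this bound holds on all of its cohomology groups, whatever their degree. If two terms of an exact triangle have this property, so does the third. We use Deligne's theorem \cite{Deligne} in the following form: if a constructible sheaf has stalks of weights $\le w$, then $H^e_c$ has weights $\le w+e$. In particular, integrating over a base of dimension $e$ raises weights by at most $2e$.

\begin{nota}
We put $w_s(n,\Phi)=2n+|\Phi|-s(n-\|\Phi\|)$. We say that $\mathrm P_Y(s)$ holds if there are constants $C_N$ such that $\cK_Y(S,n,\Phi)$ has weights $\le w_s(n,\Phi)+C_N$, for all finite fields as above, all $S$, all $n$, and all $\Phi$ with $N$ ordinary blocks. The constants may depend on $s$.
\end{nota}

The stratum with $k$ double points has dimension $n-k$, and our sheaves have weights $\le|\Phi|+2k$ on it. Hence $\mathrm P_Y(0)$ holds. We shall raise $s$ by passing back and forth between the two choices of $Y$.

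Decompose each factor $\bQ[c]_z$ in \eqref{eq:stalk} into its \emph{neutral} part $\bQ$ and its \emph{charged} part $(W\oplus W')_z$. Let $\iota_k\colon\cB_n^{(k)}\to\cB_n$ be the finite map that chooses a set $Z$ of $k$ double points. Let $\cA_Y^{(k)}$ be the sheaf on $\cB_n^{(k)}$ given by \eqref{eq:stalk}, with $Y_z$ replaced by $(W\oplus W')_z$ for $z\in Z$.

The summands with at most $k$ charged factors form a subsheaf $\cA^{\le k}\subset\cA_{\bQ[c]}$, and
\begin{equation}\label{eq:filtration}
\cA^{\le k}/\cA^{\le k-1}\cong\iota_{k*}\cA_\bQ^{(k)}.
\end{equation}
In the other direction there is an exact sequence
\begin{equation}\label{eq:resolution}
0\to\cA_\bQ\to\cA_{\bQ[c]}\to\iota_{1*}\cA^{(1)}_{\bQ[c]}\to\iota_{2*}(\cA^{(2)}_{\bQ[c]}\otimes\sgn)\to\cdots.
\end{equation}
On stalks it comes from the tensor product over $D_2$ of the complexes $\bQ[c]\to W\oplus W'$.

\begin{lem}\label{lem:charged}
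Let $0\le s\le1/3$ and assume $\mathrm P_Y(s)$. Then for $\epsilon\in\{0,1\}$ the complex
\[
R\Gamma_c\big(\cB_n;\cJ\otimes\iota_{k*}(\cA_Y^{(k)}\otimes\sgn^\epsilon)\big)
\]
has weights $\le w_s(n,\Phi)-(1-3s)k+C_N$. If $\epsilon=0$ and $j''=0$, we may replace $3s$ by $(2+\theta)s$.
\end{lem}
\begin{proof}
We use one remark repeatedly. Suppose that we fix the position of an unbranched point, or of a simple branch point, and tensor with stalks of weight zero at that point. After a finite extension of the ground field, the result is a direct summand of a sum of complexes of the same kind in which the point has been added to $S$. Indeed, an identification with a model algebra at the point trivialises these stalks.

\emph{Step 1.} Consider the space of tuples $(D,z_1,\dots,z_l)$ with $D\in\cB_n$ and with distinct points $z_i$ outside $S\cup D$. Equip it with $\cJ$ tensored with the sheaf \eqref{eq:stalk}, where now the $z_i$ are also removed from $\bP^1$ and each contributes a factor $(W\oplus W')_{z_i}$. Let $\cK^{l,\pm}(S,n,\Phi)$ be the trivial or the sign isotypic part of $R\Gamma_c$ for $\fS_l$. Put $\Psi=\Lambda^lH(W\oplus W')$ in the first case and $\Psi=\Sym^lH(W\oplus W')$ in the second.

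We claim that $\cK^{l,\pm}(S,n,\Phi)$ has weights $\le w_s(n,\Phi\otimes\Psi)+C_{N+1}$. Here $\Psi$ counts as an ordinary block. If $\Psi$ is symmetric and $j''=0$, it may instead count as a special block.

By the K\"unneth formula, $\cK_Y(S,n,\Phi\otimes\Psi)$ is a shift of an isotypic part, for a Young subgroup, of $R\Gamma_c$ of a larger space. That space parametrises a divisor $D$ together with arbitrary points $y_1,\dots,y_{|\Phi|},z_1,\dots,z_l$ outside $S\cup D_2$, each carrying the stalk of its representation. The open subset where every $z_i$ is distinct from all other points and from $D_1$ contributes $\cK^{l,\pm}(S,n,\Phi)$.

Call a point of $\bP^1$ \emph{bad} if some $z_i$ meets another point or $D_1$ there. Stratify the complement of the open subset by what lies at the bad points, and fibre each stratum over the positions of the bad points. By the remark, the fibres contribute summands of sums of complexes $\cK^{l',\pm}(S',n',\Phi')$ with $l'<l$. Here $\Phi'$ has the same blocks as $\Phi$, in possibly lower degrees.

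Each bad point uses up at least two of the points $y_i,z_i$, or at least one of them and a branch point. This lowers $w_s$ by at least $2$, or by at least $1+(2-s)$. Its position raises weights by at most $2$. The claim follows by induction on $l$.

\emph{Step 2.} The complex $\iota_k^*\cJ$ is an iterated extension of the complexes
\[
\cJ'\otimes\Lambda^l(\bQ_\ell^Z)(-l)[-l],\qquad0\le l\le k,
\]
where $\cJ'$ is the analogue of $\cJ$ for the remaining divisor of degree $n-2k$. The exterior power chooses $l$ points of $Z$ and twists them by the sign.

Fibre over the positions of the other $k-l$ points. By the remark, the fibres contribute summands of sums of complexes $\cK^{l,\pm}(S',n-2k,\Phi)(-l)$, with the sign isotypic part occurring for $\epsilon=0$. Put $\vartheta=1$ if $\Psi$ is ordinary and $\vartheta=\theta$ if it is special. Up to the constant, the weights are at most
\[
w_s(n-2k,\Phi)+(1+s\vartheta)l+2l+2(k-l)\le w_s(n,\Phi)-\big(1-(2+\vartheta)s\big)k.\qedhere
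\]
\end{proof}

The next lemma uses that the base curve has genus zero.

\begin{lem}\label{lem:neutral}
The group $H^e_c(\cB_n;\cJ\otimes\cA^{\le k})$ has weights $\le e+|\Phi|+k+1$.
\end{lem}
\begin{proof}
It suffices to treat one stratum and one cohomology sheaf $\Lambda^l(\bQ_\ell^{D_2})(-l)[-l]$ of $\cJ$. Filter $\Phi$ by means of the exact sequences
\[
0\to\bigoplus_{z\in D_2}V_z\to H^1_c(\bP^1\setminus(S\cup D_2);V)\to H^1_c(\bP^1\setminus S;V)\to0.
\]
The graded pieces are sums of direct images from coloured configuration spaces. The colour of a point of $D_2$ records whether it is charged, whether it is among the $l$ points chosen by the exterior power, and whether it is \emph{occupied}, meaning that it carries a factor $V_z$ of $\Phi$.

Let $l_0$ be the number of chosen points that are neither charged nor occupied. These points contribute only $\sgn(-l_0)[-l_0]$. The rest is pulled back from the configuration space of the other points. It is a sheaf placed in degree $l-l_0$, with weights at most
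\[
|\Phi|-\#\{\text{occupied points}\}+2(l-l_0)\le|\Phi|+k+(l-l_0).
\]
We integrate over the $l_0$ points first. They move on a punctured line $U$, and
\[
R\Gamma_c(\Conf_{l_0}(U);\sgn)=\Lambda^{l_0}R\Gamma_c(U)
\]
in the graded sense. The group $H^1_c(U)$ has weight $0$, and $H^2_c(U)$ is a line of weight $2$. After the twist and the shift, we obtain weight $2l_0$ in degree $2l_0$ and weight $2l_0+2$ in degree $2l_0+1$. Deligne's theorem for the remaining points gives the bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm:D}}
Let $0\le s\le1/3$ and assume $\mathrm P_{\bQ[c]}(s)$. Then $\mathrm P_\bQ(s)$ holds, by \eqref{eq:resolution} and Lemma \ref{lem:charged}.

Put $\kappa=n-\|\Phi\|$. If $\kappa\le0$, all the bounds we want follow from $\mathrm P_{\bQ[c]}(0)$. So assume $\kappa>0$, and put $k=\lfloor\kappa/30\rfloor$. Consider the exact sequence
\[
H_c^{2n-i}(\cJ\otimes\cA^{\le k})\to H^{2n-i}(\cK_{\bQ[c]}(S,n,\Phi))\to H_c^{2n-i}(\cJ\otimes\cA_{\bQ[c]}/\cA^{\le k}).
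\]
By \eqref{eq:filtration} and Lemma \ref{lem:charged}, the right term has weights at most
\[
2n+|\Phi|-\Big(s+\frac{1-3s}{30}\Big)\kappa+C_N.
\]
By Theorem \ref{thm:vanishing} and Proposition \ref{prop:comparison}, the middle term vanishes unless $i\ge\frac25\kappa-C_N$. In that range, Lemma \ref{lem:neutral} bounds the weights of the left term by
\[
2n+|\Phi|-\tfrac{11}{30}\kappa+C_N.
\]
Hence $\mathrm P_{\bQ[c]}(s+(1-3s)/30)$ holds. Starting from $s=0$ and iterating, we obtain $\mathrm P_{\bQ[c]}(s)$ for values of $s$ arbitrarily close to $1/3$.

Fix such a value with $s+(1-\theta)/90>1/3$, and repeat the argument once more for systems with $j''=0$. The last clause of Lemma \ref{lem:charged} now replaces $1-3s$ by $1-(2+\theta)s\ge(1-\theta)/3$. This proves Theorem \ref{thm:D} with the constant $s+(1-\theta)/90$.\qed

\section{Proofs of the main theorems}
\label{sec:proofs}
In this section $q$ is prime to $d!$ and large in terms of $d$. Constants implied by $\ll$ may depend on $d$ and $q$, but not on the boundary datum. In estimates at a single place, constants implied by $O$ depend only on $d$.

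\subsection{Multiplicative weights}
Let $\Hur_n\subset\Hur_n^+$ be the locus of smooth covers. It is empty unless $n+\sum_{P\in S}N(A_P)\deg P$ is even.

\begin{prop}\label{prop:LL}
There are $I_d,J_d>0$, depending only on $d$, such that for $n>I_di+J_d$ of the right parity the map $\Hur_n\to\Conf_n(\bP^1\setminus S)$ induces an isomorphism on geometric $H_i$.
\end{prop}
\begin{proof}
As in Proposition \ref{prop:comparison} we may work with $\cG_\Sigma$. Choose disjoint arcs from the boundary component containing $I$ to the other boundary components. An object of $\cG_\Sigma$ is then given by a tuple in $c^n$ and the holonomies along these arcs.

We first show that $\Hur_n$ is non-empty and connected for $n\ge C$. By Proposition \ref{prop:Q}, a full cover has a full half-disc. So we may assume that its tuple generates $G$. Dragging a branch point across an arc multiplies the holonomy of that arc by the transposition of the point. By the Clebsch--Hurwitz theorem we can make this transposition arbitrary while the others generate $G$. Thus we can make all holonomies trivial. The product of the tuple is then prescribed, and the same theorem gives existence and uniqueness.

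Now \cite[Theorem 1.4.9]{LL2} states, for a finite bijective Hurwitz module over $c$, that each component with generating labels has the same rational homology as its image in the quotient module by $c$. The range is linear and depends only on $c$. Our module is that of \cite[Example 2.1.3]{LL2}, used also in \cite{Bianchi}, with prescribed boundary monodromies and with the holonomies recorded. Recording them does not change the action on labels, so the module is bijective. By the previous paragraph its quotient is the trivial module, whose spaces are the $\Conf_n(\Sigma)$.
\end{proof}

\begin{nota}
For a boundary datum $S$ over $\bF_q$, let $\cF_S$ be the set of degree $d$ extensions $K$ with geometric Galois group $G$ and with $K_P\cong A_P$ for $P\in S$. Given functions $f_P$ on the algebras at the places $P\notin S$, we put
\begin{gather*}
\mathrm{Sum}_S(f)=\sum_{K\in\cF_S}\prod_{P\notin S}f_P(K_P),\\
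\Pi_S(f)=\frac q{q-1}\prod_{P\in S}\frac{1-|P|^{-1}}{\#\Aut(A_P)}\prod_{P\notin S}\Big((1-|P|^{-1})\sum_A\frac{f_P(A)}{\#\Aut(A)}\Big).
\end{gather*}
We let $e_P(A)=\tau^{N(A)\deg P}$ if $N(A)\le1$, and $e_P(A)=0$ otherwise.
\end{nota}

\begin{lem}\label{lem:mainterm}
There is $0<\delta_0\le1/d$, depending only on $d$, with the following property. Suppose that the $f_P(A)$ are holomorphic for $|\tau|\le q^{-1+\delta_0}$ and satisfy
\[
f_P(A)=e_P(A)+O(|P|^{-1-1/(2d)})
\]
there. Then $(1-q^2\tau^2)\,\mathrm{Sum}_S(f)$ extends holomorphically to this disc, is $\ll C^{\deg S}$ on it, and takes the value $\Pi_S(f)$ at $\tau=1/q$.
\end{lem}
\begin{proof}
First let $f=e$. The coefficient of $\tau^n$ in $\mathrm{Sum}_S(e)$ is $\#\Hur_n(\bF_q)/\prod_{P\in S}\#\Aut(A_P)$. We apply the trace formula, Proposition \ref{prop:LL}, Deligne's theorem, and the cell count from Proposition \ref{prop:comparison}. For $n$ of the right parity this gives
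\[
\#\Hur_n(\bF_q)-\#\Conf_n(\bP^1\setminus S)(\bF_q)\ll C^{n+\deg S}q^{n-n/(2I_d)}.
\]
If $\delta_0\le1/(4I_d)$, these errors contribute a function that is holomorphic and $\ll C^{\deg S}$ on the disc. The configuration spaces contribute the even or the odd part of
\[
\prod_{P\notin S}(1+\tau^{\deg P})=\frac{\prod_{P\in S}(1-\tau^{\deg P})\prod_{P\notin S}(1-\tau^{2\deg P})}{(1-\tau)(1-q\tau)}.
\]
The sum of $1/\#\Aut(A)$ is $1$ over the algebras with $N(A)=0$, and also over those with $N(A)=1$. The statement for $e$ follows.

In general we expand the product as
\[
\mathrm{Sum}_S(f)=\sum_{S'\supseteq S}\mathrm{Sum}_{S'}(e)\prod_{P\in S'\setminus S}(f_P-e_P)(A_P),
\]
where $S'$ runs over the boundary data extending $S$. There are at most $C$ algebras at each place. So, for large $q$, the sum converges uniformly on the disc after multiplication by $1-q^2\tau^2$. The same expansion holds for $\Pi_S(f)$.
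\end{proof}

\subsection{A series in two variables}
Let $L_A$ and $L_A'$ be the local Artin factors of $W$ and $W'$ for an algebra $A$ at $P$. Thus
\[
L_A(w)=(1-w^{\deg P})\prod_\fp(1-w^{\deg\fp})^{-1}.
\]
For $A$ unramified, let $\nu(A)$ be the trace of Frobenius on $\bQ[c]$. We put
\[
\psi_P(A)=\begin{cases}
L_A(w)L'_A(w')+\nu(A)(1-|P|)T^{2\deg P}&\text{if }N(A)=0,\\
T^{\deg P}L_A(w)L'_A(w')&\text{if }N(A)=1,\\
0&\text{otherwise,}
\end{cases}
\]
and we let $\cZ_S=\mathrm{Sum}_S(\psi)$, a formal power series.

A rational point of $\Hur_n^+$ consists of a field $K$, identifications at $S$, a divisor $D_2$, and one of $\nu(K_P)$ pairs of sheets at each place $P$ of $D_2$. The trace of Frobenius on $\cJ$ is $\prod_{P\in D_2}(1-|P|)$. Moreover $\det(1-w\,\mathrm{Fr}\mid H(W))$ is the product of the factors $L_{K_P}(w)$ outside $S\cup D_2$, and likewise for $W'$. The trace formula therefore gives
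\begin{equation}\label{eq:trace}
\cZ_S\cdot\prod_{P\in S}\#\Aut(A_P)=\sum_{n,j,j'}\mathrm{tr}\big(\mathrm{Fr}\mid\cK(n,j,j')\big)\,T^n(-w)^j(-w')^{j'}.
\end{equation}

\begin{nota}
From now on we substitute $w'=qT^2$, and we put
\[
v=\frac1{qw},\qquad\tau=q^{1/2}wT,\qquad\widehat\cZ_S(T,w)=(1-q^2\tau^2)\cZ_S,
\]
\[
\gamma_P(A)=(q^{1/2}w)^{N(A)\deg P}\,\frac{L_A(v)}{L_A(w)}.
\]
\end{nota}

\begin{prop}\label{prop:continuation}
There is $0<\epsilon\le1/40$, depending only on $d$, such that the following hold.
\begin{enumerate}
\item The series $\widehat\cZ_S(T,qT^2)$ converges for $|T|\le q^{-5/6+\epsilon}$, where it is $\ll(Cq^{1/10})^{\deg S}$.
\item At the points $(T,w)=(q^{-1/2}v,v^2)$ with $v^3=1/q$ we have
\begin{equation}\label{eq:residue}
\widehat\cZ_S=(qw^2)^{1-d}\,\Pi_S(\psi\gamma)\prod_{P\in S}\gamma_P(A_P).
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: small $w$.} With $s$ and $\theta$ as in Theorem \ref{thm:D}, fix $\eta>0$ satisfying
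\[
\tfrac13+2\eta\le s,\qquad3\eta\le\tfrac16(1-\theta),\qquad\eta\le\tfrac1{20d}.
\]
Since $\mathrm P_{\bQ[c]}(0)$ holds, Theorem \ref{thm:D} remains true with $\frac13+2\eta$ in place of $s$. Take $|T|=q^{-5/6+\eta}/(2C)$ and $|w|=q^{-2/3-\eta}$. Then $|w'|\le q^{-1/2-\theta(1/6+\eta)}$. By \eqref{eq:trace} and Proposition \ref{prop:comparison}, the series converges absolutely, and
\begin{equation}\label{eq:first}
\widehat\cZ_S\ll C^{\deg S}\qquad\text{for }|w|=q^{-2/3-\eta},\ |\tau|\le q^{-1}/(2C).
\end{equation}

\emph{Step 2: large $w$.} For a field $K$ of genus $g$, the product $L_K=\prod_PL_{K_P}$ is a polynomial and satisfies $L_K(w)=(qw^2)^gL_K(v)$. By the Riemann--Hurwitz formula we obtain, for $|w|>1$ and small $T$,
\[
\cZ_S=(qw^2)^{1-d}\,\mathrm{Sum}_S(\psi\gamma)\prod_{P\in S}\gamma_P(A_P).
\]
The function $\psi_P\gamma_P$ equals $\tau^{\deg P}L_A(v)L'_A(w')$ if $N(A)=1$. If $N(A)=0$ it equals
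\begin{equation}\label{eq:unramified}
L_A(v)\Big(L'_A(w')-\nu(A)(1-|P|^{-1})\,w'^{\deg P}L_A(w)^{-1}\Big).
\end{equation}
Let $q^{1/(2d)}\le|w|\le q^{1/d}$ and $|\tau|\le q^{-1+\delta_0}$. Then $|v|\le q^{-1-1/(2d)}$ and
\[
|w'||w|^{d-1}=|\tau|^2|w|^{d-3}\le q^{-1-1/d}.
\]
So Lemma \ref{lem:mainterm} applies. It gives \eqref{eq:residue} for $\tau=1/q$ and these values of $w$. It also gives
\begin{equation}\label{eq:second}
\widehat\cZ_S\ll(Cq^d)^{\deg S}\qquad\text{for }|w|=q^{1/d},\ |\tau|\le q^{-1+\delta_0}.
\end{equation}

\emph{Step 3: interpolation.} Apply Cauchy's estimates to \eqref{eq:first} and \eqref{eq:second}, and take geometric means with weight $\lambda$ on the second. As the coefficient of $T^n$ has degree at most $C(n+\deg S)$ in $w$, the series $\widehat\cZ_S$ converges and is $\ll(Cq^{\lambda d})^{\deg S}$ for
\[
|w|=q^{-2/3-\eta+\lambda(2/3+\eta+1/d)},\qquad|\tau|\le q^{-1+\lambda\delta_0}/(4C).
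\]
Put $\epsilon=\eta\delta_0/6$. If $|w|\ge q^{-2/3}$ then $\lambda\ge\eta$. So for large $q$ we have convergence on the region
\[
q^{-2/3}\le|w|\le q^{1/d},\qquad|\tau|\le q^{-1+3\epsilon}.
\]
If $w=qT^2$ and $|T|=q^{-5/6+\epsilon}$, then $|w|=q^{-2/3+2\epsilon}$, $|\tau|=q^{-1+3\epsilon}$ and $\lambda\le2\eta$. This proves (1).

\emph{Step 4: the residue.} On the divisor $\tau=1/q$ we have $T=q^{-1/2}v$ and $w'=v^2$. By Steps 2 and 3, it suffices to show that $\Pi_S(\psi\gamma)$ is holomorphic there for $q^{-1-1/d}<|v|<q^{-1/4}$. Put $y=v^{\deg P}$, so that $w^{\deg P}=1/(|P|y)$. On this annulus
\[
y^2(L_A(w)^{-1}-1)=O(|P|^{-1-1/d}).
\]
Let $\chi(A)$ be the trace of Frobenius on $\bQ^d=\bQ\oplus W$. Then \eqref{eq:unramified} equals
\[
L_A(v)\big(1-\chi(A)y^2\big)+O(|y|^4+|P|^{-1-1/d}).
\]
The invariants of $\Sym^*W$ have Hilbert series $1+y^2+y^3+\cdots$, and those of $\Sym^*W\otimes\bQ^d$ have Hilbert series $1+y+\cdots$. So the average of the first term over unramified algebras is
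\[
(1+y^2+y^3)-y^2(1+y)+O(|y|^4)=1+O(|y|^4).
\]
The algebras with $N(A)=1$ contribute $|P|^{-1}(1+O(|y|))$. The Euler factor of $\Pi_S(\psi\gamma)$ is thus $1+O(|y|^4+|P|^{-1-1/d})$, and the product converges locally uniformly on the annulus.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
A field with Galois group $G$ has geometric Galois group $G$ or the alternating group. In the second case it has no simple branch point. If its discriminant has degree $n$, it then has at most $n/2$ geometric branch points. There are at most $C^nq^{n/2}$ such fields, and we may ignore them.

Both sides of the formula are additive in each $\Omega_P$. So we may assume that $\Omega$ is given by one boundary datum $S_0$. Put
\[
Z(T)=\sum_{K\in\cF_{S_0}}T^{n(K)},\qquad n_0=\sum_{P\in S_0}N(A_P)\deg P.
\]
The series $Z$ is even. With $w=qT^2$, define
\[
\phi_P(A)=(1-w^{\deg P})T^{N(A)\deg P}-\psi_P(A).
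\]
For unramified $A$ the terms linear in $w^{\deg P}$ cancel. Indeed $|P|T^{2\deg P}=w^{\deg P}$, and $\nu(A)-1$ is the trace of Frobenius on $W\oplus W'$. Hence, for every $A$ and for $|T|\le q^{-5/6+\epsilon}$,
\[
\phi_P(A)=O(|w|^{2\deg P})=O(|P|^{-4/3+4\epsilon}).
\]
Expanding the product of the functions $\psi_P+\phi_P$ gives
\[
(1-q^5T^6)\,Z(T)\prod_{P\notin S_0}(1-w^{\deg P})=T^{n_0}\sum_{S\supseteq S_0}\widehat\cZ_S(T,qT^2)\prod_{P\in S\setminus S_0}\phi_P(A_P).
\]
We have $-\frac43+4\epsilon+\frac1{10}<-1$. By Proposition \ref{prop:continuation}(1), the right side therefore converges uniformly for $|T|\le q^{-5/6+\epsilon}$. The product of $1-w^{\deg P}$ over all places is $(1-w)(1-qw)$. So $Z$ is meromorphic on this disc, with at most simple poles at $T^2=q^{-2}$ and at $T^6=q^{-5}$.

Apply Lemma \ref{lem:mainterm} to $f_P(A)=\tau^{N(A)\deg P}$. It shows that $(1-q^2T^2)Z(T)$ takes the value $\frac q{q-1}E_\Omega(0)$ at $T=1/q$. This gives the leading term.

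Now let $v^3=1/q$ and $T=q^{-1/2}v$, so that $w=v^2$ and $qw^2=v$. At this point
\[
(1-w^{\deg P})T^{N(A)\deg P}\gamma_P(A)=(1-v^{\deg P})\,|P|^{-N(A)}\prod_\fp(1+v^{\deg\fp}).
\]
Summing \eqref{eq:residue} over $S$ replaces $\psi_P$ by $\psi_P+\phi_P$ in the Euler product. We conclude that $(1-q^5T^6)Z(T)$ takes the value $\frac q{q-1}v^{1-d}E_\Omega(v)$.

As $v$ varies, $T^2=v^2/q$ runs through the three roots of $1-q^5T^6$, regarded as a polynomial in $T^2$. For $n=2g+2d-2$, each root contributes
\[
\frac13\cdot\frac q{q-1}\,v^{1-d}E_\Omega(v)\Big(\frac q{v^2}\Big)^{n/2}=\frac13\cdot\frac q{q-1}\,E_\Omega(v)\,v^gq^n
\]
to the coefficient of $T^n$. After we subtract the polar parts, Cauchy's estimate bounds the remainder by $O(q^{(5/6-\delta)n})$, with $\delta=\epsilon/2$.\qed

\subsection{Proof of Corollary \ref{cor:B}}
Let $v^3=1/q$ and $y=v^{\deg P}$, so that $|P|^{-1}=y^3$. On average, a permutation of $d$ letters has one invariant subset of each size. So the unramified algebras contribute $1+y+\dots+y^d$ to the sum in $E_P(v)$. The algebras with $N(A)=1$ contribute $y^3(1+y)(1+y+\dots+y^{d-2})$, and the others contribute $O(|y|^6)$. As $d\ge5$, we get
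\[
E_P(v)=1+y^4+O(|y|^6).
\]
Comparing with the zeta function of $\bP^1$ at $v^4$, and using $qv^4=v$, we find $\prod_PE_P(v)=(1-v)^{-1}(1+O(1/q))$. Therefore
\[
E_\Omega(v)=\frac{-v\,(1+O(1/q))}{(1-v)^2(1-v^2)}=-v-2v^2-4v^3+O(q^{-4/3}).
\]
The average of $v^{g+m}$ over the three values of $v$ is $q^{-(g+m)/3}$ if $3$ divides $g+m$, and zero otherwise. The corollary follows.\qed

\end{document}
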